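# Einstein metrics with a torus action of cohomogeneity two: conformal rigidity and the five-sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Einstein metric on $S^5$ with an effective isometric $T^3$-action is round. No curvature assumption is made. The statement is false for $T^2$, and false for the maximal torus on $S^6,\dots,S^9$. More generally, a $T^{n-2}$-invariant Einstein metric on a closed simply connected $n$-manifold is determined up to scale by the conformal class of its labelled orbit polygon. We also bound the invariant coindex and nullity, deduce that toric Sasaki–Einstein five-manifolds have no invariant infinitesimal Einstein deformations, and prove a uniqueness theorem for static vacuum solutions with positive cosmological constant.

## 1. Introduction

Let $n\ge4$ and $r=n-2$. Let $T=\mathbb R^r/2\pi\mathbb Z^r$ act smoothly and effectively on a closed simply connected manifold $M^n$. The following facts are classical [OR, KMP, Oh].

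- The orbit space $\Sigma=M/T$ is a polygon with $k\geq r$ edges, and the action is free over its interior $\Sigma^\circ$.
- Over the $i$-th open edge the isotropy group is the circle generated by a primitive vector $\pm v_i\in\mathbb Z^r$, the *label* of the edge. Over a vertex it is the product of the two adjacent circles.
- Adjacent labels are part of a lattice basis, and the labels together generate $\mathbb Z^r$.
- We have $k=b_2(M)+2$ if $n=4$, and $k=b_2(M)+3$ if $n=5$.

An invariant metric induces a quotient metric on $\Sigma$. A *conformal equivalence* of two orbit polygons is a homeomorphism that is conformal in the interior, with either orientation, and maps each edge onto an edge with the same label.

An invariant Einstein metric has $\operatorname{Ric}=\lambda g$ with $\lambda>0$. This follows from Bochner's theorem, since there is a nontrivial Killing field with a zero.

### Previous results

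For $n=4$, Liu [Liu] showed that the action on an Einstein manifold is polar and that the orbit volume is the first Dirichlet eigenfunction of $\Sigma$ (see also Dammerman [Da]). He deduced that an invariant Einstein metric is determined by the action and the full quotient metric. He then classified those with nonnegative sectional curvature.

In 2026 the curvature assumption was removed. Chen–Dong [CD], Li–Sun [LS] and Broder–Lafuente [BL] proved that every $T^2$-invariant Einstein metric on $S^4$ is round. Li–Sun proved uniqueness and invariant nondegeneracy for all six classical toric Einstein four-manifolds. The rigidity proofs in [LS, BL] rest on identities for the Weyl tensors $W^\pm$, which are special to dimension four.

Toric Einstein metrics on $\#m(S^2\times S^2)$ were constructed for all $m$ by Ozuch [Oz], in [LS, BL], and by Chu–Stern [CS]. To my knowledge, Liu's theorem is the best uniqueness statement available for them when $m\geq2$.

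In dimension five, Cho–Futaki–Ono [CFO] proved uniqueness among compatible toric *Sasaki*–Einstein metrics. I know of no earlier uniqueness theorem among all $T^3$-invariant Einstein metrics, even on $S^5$.

### New results

**Theorem A.** *Every Einstein metric on $S^5$ that admits an effective isometric $T^3$-action has constant curvature.*

This is sharp in two ways. Böhm [Bö] found non-round Einstein metrics on $S^5$ invariant under $SO(3)\times SO(3)$, which has rank two. For $6\le n\le 9$ he found non-round Einstein metrics on $S^n$ invariant under $SO(4)\times SO(n-3)$, which contains a maximal torus of $SO(n+1)$.

Theorem A is a case of the following result. The condition $k\geq3$ excludes only $S^4$.

**Theorem B.** *Let $(M_0,g_0)$ and $(M_1,g_1)$ be closed simply connected Einstein $n$-manifolds with the same Einstein constant and with effective isometric $T^{n-2}$-actions. Suppose $k\geq3$. Then every conformal equivalence of their orbit polygons is induced by an equivariant isometry.*

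A conformal $k$-gon is a disc with $k$ marked boundary points, modulo Möbius transformations. So for each action, the moduli space of invariant Einstein metrics injects into $\mathbb R^{k-3}$. In dimension four this replaces the quotient metric in Liu's theorem by $b_2-1$ real numbers.

**Corollary C.** *For a given action with $k\geq 3$, there is, up to scaling and equivariant isometry, at most one invariant Einstein metric for which the isometry group of $\Sigma$ is transitive on edges. In particular, for every $m\geq1$, the Chu–Stern metric on $\#m(S^2\times S^2)$ is the only Einstein metric in its toric–dihedral symmetry class.*

Write $\Delta_L$ for the Lichnerowicz Laplacian, and TT for trace-free and divergence-free. TT eigentensors of $\Delta_L$ with eigenvalue below $2\lambda$ are the *unstable directions*. Those with eigenvalue $2\lambda$ are the *infinitesimal Einstein deformations*.

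**Theorem D.** *For an invariant Einstein metric with $k\ge3$, the invariant TT eigentensors of $\Delta_L$ with eigenvalue at most $2\lambda$ span a space of dimension at most $k-3$.*

**Corollary E.** *A closed simply connected toric Sasaki–Einstein five-manifold has exactly $b_2$ invariant unstable directions, and no nonzero invariant infinitesimal Einstein deformation.*

Theorem F in Section 7 gives the analogues of Theorems A and B for static vacuum solutions. For $k\ge4$ we do not decide whether one action can carry Einstein metrics with two different conformal polygons.

### Method

We start from Liu's reduction to the orbit polygon and from the distinguished role of the orbit volume $\phi$. Let
$$
\mathcal E(g)=\operatorname{Vol}(g)^{-r/n}\int_M R_g\,dV_g .
$$
We show that an Einstein metric is the strict global *maximum* of $\mathcal E$ among invariant metrics with the same conformal polygon and the same $\phi$. By Obata's theorem it is also the global *minimum* of $\mathcal E$ in its conformal class. A conformal change can prescribe $\phi$, so any two Einstein metrics with the same conformal polygon can be compared in both directions.

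Concavity at fixed orbit volume appears in the existence proof of Chu–Stern [CS], for diagonal four-dimensional metrics with dihedral symmetry. Our comparison identity is also related to the Mazur and Bunting identities for Ricci-flat black holes [Ma], and to convexity of the energy of maps into nonpositively curved spaces, as used in [SZ]. The new ingredients are an exact identity valid for all dimensions and labels, and its combination with Obata's theorem to give uniqueness.

## 2. The orbit polygon

Let $g$ be any smooth invariant metric and $h$ its quotient metric. Let $V_a$ be the action fields of a lattice basis, and put
$$
G_{ab}=g(V_a,V_b),\qquad \phi=\sqrt{\det G}.
$$

Consider a point of $\Sigma$ lying on $m\in\{1,2\}$ edges. Choose a lattice basis that begins with their labels. By the slice theorem, a neighbourhood of the orbit is equivariantly an open set in
$$
\mathbb C^m\times\mathbb R^{2-m}\times T^{r-m}.
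$$
Use coordinates $z_j=x_j+iy_j$ for $j\le m$, a real coordinate $x_2$ if $m=1$, and angles $\theta^l$ for $l>m$.

The subgroup $\mathbb Z_2^m\subset T$ acts on the surface $S=\{y=0,\ \theta=0\}$ by the reflections $x_j\mapsto-x_j$, $j\leq m$. The quotient is a neighbourhood in $\Sigma$. This makes $\Sigma$ a smooth reflection orbifold. A *reflection chart* is any orbifold chart in which the local group acts in this way.

By Whitney's theorem on even functions, smooth orbifold functions on $\Sigma$ are exactly the smooth invariant functions on $M$.

**Lemma 2.1.** *The metric $h$ is a smooth orbifold metric. In every reflection chart,*
$$
G=DHD,\qquad D=\operatorname{diag}(x_1,\dots,x_m,1,\dots,1),
$$
*where $H$ is smooth and positive definite. On $\{x_j=0\}$, for $j\le m$,*
$$
H_{jl}=0\quad(l\ne j),\qquad H_{jj}\,|dx_j|_h^2=1. \tag{1}
$$

*Proof.* First use the chart $S$. Along $S$ we have $dx_j=d|z_j|$ where $x_j>0$. Hence $h^{-1}(dx_i,dx_j)=g^{-1}(dx_i,dx_j)$, and this defines a smooth, positive definite, reflection-invariant tensor on $S$.

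The action fields along $S$ are $x_j\partial_{y_j}$ and $\partial_{\theta^l}$. So $G=DHD$, where $H$ is the Gram matrix of the vectors $\partial_{y_j},\partial_{\theta^l}$.

At a point with $z_j=0$, the $j$-th circle rotates the $z_j$-plane and fixes the other coordinate vectors. This plane is therefore orthogonal to those vectors, and $g$ restricts on it to a multiple of the Euclidean metric. This gives (1).

In another reflection chart we have $x_j'=a_jx_j$ for $j\leq m$, with $a_j$ smooth and positive. Such a change preserves the conclusions. ∎

In particular, $\phi$ is $x_1\cdots x_m$ times a smooth positive even function.

A smooth orbifold metric has isothermal reflection charts. By Schwarz reflection in such charts, a conformal equivalence of orbit polygons is an orbifold diffeomorphism. We use it to identify the two polygons. Lemma 2.1 then applies to both metrics in the same charts, and
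$$
\phi_0/\phi_1\ \text{ is a smooth positive function on each of the two manifolds.} \tag{2}
$$

## 3. The reduced Einstein equations

Let $M^\circ$ be the preimage of $\Sigma^\circ$. On it,
$$
g=h+G_{ab}(d\theta^a+A^a)(d\theta^b+A^b),\qquad dA=f\,d\mathrm{vol}_h,
$$
with $f:\Sigma^\circ\to\mathbb R^r$. Put
$$
u=\log\phi,\qquad J=G^{-1}dG,\qquad\text{so that }\operatorname{tr}J=2\,du .
$$
For matrix-valued one-forms write $\langle P,Q\rangle=\sum_\alpha\operatorname{tr}\big(P(e_\alpha)Q(e_\alpha)\big)$, where $e_1,e_2$ is $h$-orthonormal. Write $|J|^2=\langle J,J\rangle$. The operators $\operatorname{div}$ and $\Delta=\operatorname{div}\nabla$, and the Gauss curvature $K$, refer to $h$.

We use three standard curvature formulas for torus bundles (see [Lo, §4.2]).

- The scalar curvature is
$$
R_g=2K-2\Delta u-|du|^2-\tfrac14|J|^2-\tfrac12 f^{\mathsf T}Gf. \tag{3}
$$
- The horizontal part of $\operatorname{Ric}(V_a,\cdot)$ is $\pm\frac1{2\phi}*d(\phi Gf)_a$.
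- If $f=0$, the vertical Ricci endomorphism is $-\frac1{2\phi}\operatorname{div}(\phi J)$.

The next lemma is the argument of [Liu, Da], which works in every dimension.

**Lemma 3.1.** *If $\operatorname{Ric}_g=\lambda g$, then $f=0$ and*
$$
\operatorname{div}(\phi J)=-2\lambda\phi\, I. \tag{4}
$$

*Proof.* The mixed Ricci curvature vanishes, so $\phi Gf$ is constant. The component $(Gf)_a$ is the value of the smooth two-form $dV_a^\flat$ on a horizontal orthonormal frame, so it is bounded. Since $\phi\to0$ at $\partial\Sigma$, the constant is zero. Equation (4) is then the vertical Einstein equation. ∎

The trace of (4) is Liu's eigenfunction equation $-\Delta\phi=r\lambda\phi$.

If $f=0$, we can choose $\theta$ so that $A=0$, because $\Sigma^\circ$ is a disc. So two metrics with $f=0$ and the same $(h,G)$ are equivariantly isometric over $\Sigma^\circ$. The complement of $M^\circ$ has codimension two, so $M$ is the metric completion of $M^\circ$. The isometry therefore extends to the closed manifolds, and it is smooth by the Myers–Steenrod theorem.

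## 4. The comparison identity

Let $G,\tilde G$ be smooth positive definite matrix functions on $\Sigma^\circ$. The matrix $G^{-1}\tilde G$ has positive eigenvalues. Put
$$
X=\log(G^{-1}\tilde G),\qquad \tilde J=\tilde G^{-1}d\tilde G,\qquad
\mathcal D=|\tilde J|^2-|J|^2-2\langle J,dX\rangle .
$$

**Lemma 4.1.**

(a) *We have $\mathcal D\ge0$, and $dX=0$ wherever $\mathcal D=0$.*

(b) *Let $\tilde G_t$ be a smooth family with $\tilde G_0=G$, and let $\dot X=\partial_tX_t|_{t=0}$. Then $\mathcal D^{(2)}=\lim_{t\to0}t^{-2}\mathcal D_t$ exists pointwise, and $d\dot X=0$ wherever $\mathcal D^{(2)}=0$.*

*Proof.* (a) The quantity $\mathcal D$ is unchanged by a constant change of basis of $\mathbb R^r$. At a given point we may therefore assume $G=I$ and $\tilde G=\operatorname{diag}(e^{\xi_a})$. Let $\partial$ be the derivative along one vector $e_\alpha$, and define
$$
B=\partial G,\qquad \tilde B=\tilde G^{-1/2}(\partial\tilde G)\tilde G^{-1/2},\qquad s=s_{ab}=\tfrac12(\xi_a-\xi_b).
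$$
Both $B$ and $\tilde B$ are symmetric, and
$$
\partial(G^{-1}\tilde G)_{ab}=e^{(\xi_a+\xi_b)/2}\big(\tilde B_{ab}-e^{-s}B_{ab}\big).
$$
The differential of the logarithm at $\operatorname{diag}(e^{\xi_a})$ multiplies the $(a,b)$ entry by $(\xi_a-\xi_b)/(e^{\xi_a}-e^{\xi_b})$. Hence
$$
(\partial X)_{ab}=\frac{s}{\sinh s}\big(\tilde B_{ab}-e^{-s}B_{ab}\big), \tag{5}
$$
with the continuous interpretation at $s=0$. After symmetrizing in $a,b$, the contribution of $e_\alpha$ to $\mathcal D$ is
$$
\sum_{a,b}\left[\Big(\tilde B_{ab}-\frac{s}{\sinh s}B_{ab}\Big)^2+\Big(2s\coth s-1-\frac{s^2}{\sinh^2s}\Big)B_{ab}^2\right]. \tag{6}
$$
For $s\ne0$ we have $s\coth s>1>s/\sinh s>0$. So (6) is nonnegative. If it vanishes, then $B_{ab}=\tilde B_{ab}=0$ when $s\neq0$, and $B_{ab}=\tilde B_{ab}$ when $s=0$. In both cases (5) vanishes.

(b) By (a), $\mathcal D$ is a smooth nonnegative function of the 1-jet of $\tilde G$, and it vanishes at the 1-jet of $G$. So the limit exists and depends only on $\dot X$, and we may take $\tilde G_t=Ge^{t\dot X}$. Arrange $G=I$ and $\dot X=\operatorname{diag}(\xi_a)$ at the point. Expanding (5) and (6) in $t$, the contribution of $e_\alpha$ to $\mathcal D^{(2)}$ is
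$$
\sum_{a,b}\Big[\big((\partial\dot X)_{ab}-s_{ab}B_{ab}\big)^2+s_{ab}^2B_{ab}^2\Big].
$$
This vanishes only if $\partial\dot X=0$. ∎

**Proposition 4.2.** *Let $(M,g)$ be an invariant Einstein metric with constant $\lambda$. Let $(\tilde M,\tilde g)$ be any smooth invariant metric with a conformally equivalent orbit polygon. Identify the polygons, write $\tilde h=e^{2\sigma}h$, and assume that $\tilde\phi=\phi$.*

*Let a bar denote the average with respect to $\phi\,d\mathrm{vol}_h$, and put*
$$
V=\operatorname{Vol}(g),\qquad q=\frac{\operatorname{Vol}(\tilde g)}{V}=\overline{e^{2\sigma}},\qquad
Q=\tfrac14\mathcal D+\tfrac12e^{2\sigma}\tilde f^{\mathsf T}\tilde G\tilde f .
$$
*Then*
$$
\frac{q^{r/n}}{V^{2/n}}\big(\mathcal E(g)-\mathcal E(\tilde g)\big)
=\overline Q+r\lambda\big(\log q-2\overline\sigma\big)+n\lambda\Big(q^{r/n}-1-\frac rn\log q\Big). \tag{7}
$$
*All three terms on the right are nonnegative. Thus $\mathcal E(\tilde g)\le\mathcal E(g)$. If equality holds, the identification of the polygons is induced by an equivariant isometry.*

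*Proof.* **Step 1: a divergence identity.** We have $e^{2\sigma}\tilde K=K-\Delta\sigma$ and $\tilde u=u$. Apply (3) to both metrics and use Lemma 3.1. With all norms taken with respect to $h$,
$$
e^{2\sigma}R_{\tilde g}=n\lambda-2\Delta\sigma-\tfrac12\langle J,dX\rangle-Q.
$$
Define the one-form
$$
\eta=2\,d\sigma+\tfrac12\operatorname{tr}\big(J(X-2\sigma I)\big).
$$
Since $\tilde\phi=\phi$, we have $\operatorname{tr}X=0$. Using (4) and $\operatorname{tr}J=2\,du$,
$$
\begin{aligned}
\phi^{-1}\operatorname{div}(\phi\eta)
&=2\Delta\sigma+2\langle du,d\sigma\rangle-\lambda\operatorname{tr}(X-2\sigma I)+\tfrac12\langle J,dX\rangle-2\langle du,d\sigma\rangle\\
&=2\Delta\sigma+2r\lambda\sigma+\tfrac12\langle J,dX\rangle .
\end{aligned}
$$
Therefore
$$
e^{2\sigma}R_{\tilde g}=n\lambda+2r\lambda\sigma-Q-\phi^{-1}\operatorname{div}(\phi\eta). \tag{8}
$$

**Step 2: $\eta$ is smooth up to the edges and vertices.** In a reflection chart write $G=DHD$ and $\tilde G=D\tilde HD$. Then
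$$
X-2\sigma I=D^{-1}ZD,\qquad Z=\log\big(e^{-2\sigma}H^{-1}\tilde H\big), \tag{9}
$$
where $Z$ is smooth and $HZH^{-1}=Z^{\mathsf T}$. With $L=D^{-1}dD$ we have
$$
J=D^{-1}\big(H^{-1}LH+H^{-1}dH+L\big)D.
$$
Consequently
$$
\operatorname{tr}\big(J(X-2\sigma I)\big)=\operatorname{tr}(H^{-1}dH\,Z)+2\sum_{j\le m}Z_{jj}\frac{dx_j}{x_j}.
$$
On $\{x_j=0\}$, condition (1) says that the $j$-th rows and columns of $H$ and $\tilde H$ vanish off the diagonal, and that $\tilde H_{jj}=e^{2\sigma}H_{jj}$. Hence
$$
Z_{jj}=0\quad\text{on }\{x_j=0\}. \tag{10}
$$
So $Z_{jj}/x_j$ is smooth, and so is $\eta$.

**Step 3: integration.** The form $\phi\eta$ is smooth on the surface with corners $\Sigma$ and vanishes on its boundary. Multiplying (8) by $\phi$ and integrating gives
$$
\frac1V\int_{\tilde M}R_{\tilde g}\,dV_{\tilde g}=n\lambda+2r\lambda\overline\sigma-\overline Q .
$$
Since $\mathcal E(g)=n\lambda V^{2/n}$, this is (7). The three terms are nonnegative by Lemma 4.1(a), by Jensen's inequality, and by $e^y\ge1+y$, respectively.

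**Step 4: equality.** Suppose all three terms vanish. The second makes $\sigma$ constant, and the third gives $q=1$. So $\sigma=0$. The first gives $\tilde f=0$ and makes $X$ constant.

Near an open edge, whose label is the first basis vector $\mathbf e_1$, formula (9) gives
$$
(X-2\sigma I)\mathbf e_1=Z_{11}\mathbf e_1+x_1\sum_{l>1}Z_{l1}\mathbf e_l. \tag{11}
$$
By (10) this tends to zero at the edge. So the constant matrix $X$ annihilates every label. The labels span $\mathbb R^r$, so $X=0$.

Thus $(\tilde h,\tilde G)=(h,G)$ and $\tilde f=f=0$. The last paragraph of Section 3 gives the isometry. ∎

## 5. Uniqueness

We use the following consequence of Obata's theorem [Ob] and the solution of the Yamabe problem (see [LP]). A closed Einstein manifold of dimension at least three satisfies
$$
\mathcal E(e^{2\omega}g)\ge\mathcal E(g)\qquad\text{for every smooth function }\omega. \tag{12}
$$

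**Proof of Theorem B.** Identify the polygons by the given conformal equivalence, and set
$$
\omega=\frac1r\log\frac{\phi_0}{\phi_1}.
$$
By (2), $\omega$ is smooth on both manifolds. The metric $e^{2\omega}g_1$ has orbit volume function $\phi_0$, and $e^{-2\omega}g_0$ has orbit volume function $\phi_1$. Applying (12) and Proposition 4.2 alternately,
$$
\mathcal E(g_1)\le\mathcal E(e^{2\omega}g_1)\le\mathcal E(g_0)\le\mathcal E(e^{-2\omega}g_0)\le\mathcal E(g_1).
$$
So equality holds throughout. By Proposition 4.2, the conformal equivalence is induced by an equivariant isometry between $g_0$ and $e^{2\omega}g_1$.

It remains to show that $\omega=0$. Both $g_1$ and $e^{2\omega}g_1$ are Einstein. By the conformal change formula for the trace-free Ricci tensor, $\operatorname{Hess}_{g_1}e^{-\omega}$ is a multiple of $g_1$ at each point. Restricting to horizontal vectors shows that the $h_1$-gradient of $e^{-\omega}$ is a conformal vector field on $\Sigma$.

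This field is invariant under the local reflections, so it is tangent to the edges and vanishes at the vertices. Its flow consists of conformal automorphisms of a disc fixing $k\ge3$ boundary points, and is therefore trivial. So $\omega$ is constant. It is zero because the Einstein constants agree. ∎

**Proof of Theorem A.** Since $b_2(S^5)=0$, the orbit polygon is a triangle. Its labels $v_1,v_2,v_3$ generate $\mathbb Z^3$, so they form a basis.

Take the round sphere in $\mathbb C^3$ with the same Einstein constant, and let $v_j$ act by rotating the $j$-th coordinate. Its orbit polygon is a triangle with the same labels. Any two conformal triangles are equivalent, with any prescribed matching of edges, because Möbius transformations and reflections act transitively on ordered triples of distinct boundary points of the disc. Theorem B now gives an isometry with the round sphere. ∎

**Remark.** The same proof recovers the uniqueness on $\mathbb{CP}^2$ from [LS, BL]. It also recovers the theorem on $S^4$. All bigons are conformally equivalent, and the first paragraph of the proof of Theorem B does not use $k\geq3$. So an invariant Einstein metric on $S^4$ is conformal to the round metric, and hence has constant curvature.

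**Proof of Corollary C.** The isometry group of $\Sigma$ acts conformally on the disc and permutes $k\ge3$ boundary points. It is therefore finite, and conjugate into $O(2)$. If it is transitive on edges, the $k$ boundary arcs have equal length, so the conformal polygon is the regular one.

Any two such polygons for the same action are conformally equivalent by a map preserving each edge, and Theorem B applies. The symmetry class of [CS, §1.1] includes a rotation of $\Sigma$ taking each edge to the next, so it satisfies the hypothesis. ∎

## 6. The second variation

We use the following standard facts about the Hessian $\mathcal E''$ at an Einstein metric [Be, Chapter 4]. Lie derivatives of $g$ lie in its kernel. TT tensors are $\mathcal E''$-orthogonal to conformal variations. For a TT tensor $p$,
$$
\mathcal E''(p,p)=-\tfrac12V^{-r/n}\int_M\langle(\Delta_L-2\lambda)p,p\rangle\,dV_g .
$$
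By (12), $\mathcal E''\geq0$ on conformal variations.

**Proof of Theorem D.** Let $W$ be the space in the statement, so that $\mathcal E''\ge0$ on $W$.

For an invariant symmetric tensor $p$, the horizontal part $p_H$ is the derivative at $t=0$ of the quotient metric of $g+tp$. It is therefore a smooth orbifold tensor. The usual elliptic splitting on the compact orbifold $\Sigma$ gives
$$
p_H=a\,h+\mathcal L_\xi h+\tau(p),
$$
where $a$ is a function, $\xi$ is an orbifold vector field, and $\tau(p)$ is TT on $\Sigma$.

The TT tensors on $\Sigma$ correspond to holomorphic quadratic differentials on the disc that are real along the boundary and have at most simple poles at the $k$ vertices. By doubling the disc, they form a real vector space of dimension $k-3$. So it suffices to show that the linear map $\tau$ is injective on $W$. Let $p\in W$ satisfy $\tau(p)=0$.

**Step 1: gauge fixing.** The field $\xi$ lifts to a smooth invariant field on $M$. Indeed, in a slice chart its $x_j$-component, for $j\leq m$, is $a_jx_j\partial_{x_j}$ with $a_j$ even. This lifts to $a_j(x_j\partial_{x_j}+y_j\partial_{y_j})$. Any remaining component lifts directly, and an invariant partition of unity patches the local lifts.

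Put
$$
p'=p-\mathcal L_\xi g-2\omega g,
$$
where the function $\omega$ is chosen so that the vertical trace of $p'$ vanishes. It is smooth, because a vertical trace is the difference of the full trace and the horizontal trace. Then $p'_H=2\dot\sigma h$ for a smooth function $\dot\sigma$, and
$$
\mathcal E''(p',p')=\mathcal E''(p,p)+\mathcal E''(2\omega g,2\omega g)\ge0 .
$$

**Step 2: a path of competitors.** For small $t$, define smooth invariant metrics by
$$
\hat g_t^{-1}=g^{-1}-t\,g^{-1}p'g^{-1}.
$$
The inverse quotient metric is the restriction of the inverse metric to covectors pulled back from $\Sigma$. So $\hat h_t=(1-2t\dot\sigma)^{-1}h$. Also $\hat\phi_t/\phi=1+O(t^2)$, since $p'$ has zero vertical trace.

The smooth path $g_t=(\phi/\hat\phi_t)^{2/r}\hat g_t$ therefore has initial velocity $p'$ and satisfies the hypotheses of Proposition 4.2, with $\sigma_t=t\dot\sigma+O(t^2)$.

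**Step 3: the deficit vanishes to second order.** We have $\mathcal E(g_t)\ge\mathcal E(g)-O(|t|^3)$. So each of the three nonnegative terms in (7) is $O(|t|^3)$.

The $t^2$-coefficients of the second and third terms are positive multiples of the variance of $\dot\sigma$ and of the square of its mean. Hence $\dot\sigma=0$.

Fatou's lemma applied to $t^{-2}Q_t$, together with Lemma 4.1(b), gives $d\dot X=0$ and $\dot f=0$. The matrices $Z_t$ in (9) are smooth in $t$ up to the boundary. Differentiating (10) and (11) in $t$ shows that the constant matrix $\dot X$ annihilates every label. Hence $\dot X=0$.

**Step 4: conclusion.** Choose $\theta$ so that $A=0$ for $g$. By Step 3,
$$
p'=2G_{ab}\dot A^a\,d\theta^b,\qquad d\dot A=0 .
$$
Write $\dot A=d\chi$ on $\Sigma^\circ$ and put $\zeta=\chi^aV_a$. Then $p'=\mathcal L_\zeta g$, so
$$
p=\mathcal L_{\xi+\zeta}\,g+2\omega g\qquad\text{on }M^\circ .
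$$
Let $\rho$ be the distance to $\partial\Sigma$. Lemma 2.1 gives $G\ge c\rho^2I$ and $\phi\le C\rho$. Since $p'$ is bounded, $|d\chi|\le C/\rho$, and so $|\zeta|\le C(1+|\log\rho|)$. As $p$ is TT, integration by parts leaves only a boundary term:
$$
\int_{\{\rho\ge\varepsilon\}}|p|^2\,dV_g=2\int_{\{\rho=\varepsilon\}}p(\xi+\zeta,\nu)=O(\varepsilon|\log\varepsilon|),
$$
where $\nu$ is the outward unit normal. Letting $\varepsilon\to0$ gives $p=0$. ∎

**Proof of Corollary E.** Let $\Phi$ be the structure endomorphism of the Sasaki–Einstein metric. Semmelmann–Wang–Wang [SWW] proved that the tensors $\alpha(\cdot,\Phi\,\cdot)$, with $\alpha$ a harmonic two-form, form a $b_2$-dimensional space of TT tensors on which $\Delta_L-2\lambda$ is negative definite.

Harmonic forms and $\Phi$ are $T$-invariant, so these tensors are invariant. Since $b_2=k-3$, they already attain the bound of Theorem D. So there is no further invariant eigenvalue at most $2\lambda$. ∎

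## 7. Static solutions with positive cosmological constant

A *static triple* $(N^{n-1},\gamma,U)$ with constant $\lambda>0$ is a compact Riemannian manifold with boundary, with a function $U$ that is positive inside and zero on $\partial N$, such that
$$
\operatorname{Hess}_\gamma U=U(\operatorname{Ric}_\gamma-\lambda\gamma),\qquad \Delta_\gamma U=-\lambda U .
$$
The components of $\partial N$ are the *horizons*. On each one, the surface gravity $\kappa=|\nabla U|$ is a positive constant.

Let $M$ be $N\times(\mathbb R/2\pi\mathbb Z)$ with the circles over $\partial N$ collapsed. It is standard that $g=\gamma+U^2d\vartheta^2$ is Einstein with constant $\lambda$, and that $\gamma+\kappa^{-2}U^2d\vartheta^2$ extends smoothly across a horizon of surface gravity $\kappa$ (see [Ch] for the regularity). Thus $g$ has cone angle $2\pi\kappa$ there.

Suppose $N$ is simply connected and $T^{n-3}$ acts effectively, preserving $\gamma$ and $U$. Then $M$ is simply connected and carries an effective $T^{n-2}$-action with orbit polygon $N/T^{n-3}$. The horizons are the edges labelled $\partial_\vartheta$.

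**Theorem F.**

(a) *A static triple on the four-ball with an effective $T^2$-symmetry is the round hemisphere, that is, de Sitter space.*

(b) *Let $(N_i,\gamma_i,U_i)$, $i=0,1$, be simply connected static triples with the same $\lambda>0$, with effective $T^{n-3}$-symmetry, and with $k\ge3$. Suppose their labelled orbit polygons are conformally equivalent, and the surface gravities of corresponding horizons agree up to a common factor. Then the triples are isometric, up to rescaling $U$ by that factor.*

*Proof.* (a) Normalize $\kappa=1$. Then $g$ is a smooth $T^3$-invariant Einstein metric on $M=\partial(B^4\times B^2)=S^5$, so it is round by Theorem A. The field $\partial_\vartheta$ has a zero set of codimension two, so it rotates a single plane of $\mathbb R^6$. The quotient $N$ is therefore a hemisphere.

(b) Rescale $U_0$ and $U_1$ so that corresponding surface gravities are equal and all are less than $1$. Lemmas 2.1 and 3.1 still hold, except that $H_{jj}|dx_j|_h^2=\kappa^2$ on a horizon edge.

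This quantity is conformally invariant. The proof of Proposition 4.2 uses only that it is the same for the two metrics, in deriving (10). So Proposition 4.2 still applies.

In place of (12) we use Mondello's theorem [Mo]: an Einstein metric with $\lambda>0$ on a compact stratified space, with cone angles less than $2\pi$ along the codimension-two singular strata, minimizes the Yamabe quotient. For the smooth orbifold functions $\pm\omega$, the Yamabe quotient equals $\mathcal E$ of the conformal metric. This follows by integration by parts on $\Sigma$, where there is no boundary term because $\phi=0$ on $\partial\Sigma$.

The proof of Theorem B now gives $(h_0,G_0)=(h_1,G_1)$. Since $f=0$, these data determine $\gamma$ and $U^2=G_{\vartheta\vartheta}$. ∎

## References

[Be] A. Besse, *Einstein Manifolds*, Springer, 1987.

[Bö] C. Böhm, Inhomogeneous Einstein metrics on low-dimensional spheres and other low-dimensional spaces, *Invent. Math.* 134 (1998).

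[BL] K. Broder, R. Lafuente, $T^2$-invariant Einstein metrics on closed 4-manifolds, arXiv:2610.18219.

[CD] Chen, Dong, Einstein metrics with torus symmetry on $S^4$ and $\mathbb R^4$, arXiv:2610.12210.

[CFO] K. Cho, A. Futaki, H. Ono, Uniqueness and examples of compact toric Sasaki–Einstein metrics, *Comm. Math. Phys.* 277 (2008).

[Ch] P. Chruściel, On analyticity of static vacuum metrics at non-degenerate horizons, *Acta Phys. Polon. B* 36 (2005).

[CS] A. C.-P. Chu, D. Stern, A variational construction for Einstein metrics on connected sums of $S^2\times S^2$, arXiv:2610.29882.

[Da] B. Dammerman, doctoral thesis, Chapter 4, as cited in [Liu].

[KMP] S. K. Kim, D. McGavran, J. Pak, Torus group actions on simply connected manifolds, *Pacific J. Math.* 53 (1974).

[LP] J. Lee, T. Parker, The Yamabe problem, *Bull. Amer. Math. Soc.* 17 (1987).

[LS] M. Li, S. Sun, Compact toric Einstein four-manifolds, arXiv:2610.10425.

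[Liu] T. Liu, Toric Einstein 4-manifolds with non-negative sectional curvature, arXiv preprint, November 2023; published 2025.

[Lo] J. Lott, Dimensional reduction and the long-time behavior of Ricci flow, *Comment. Math. Helv.* 85 (2010).

[Ma] P. Mazur, Proof of uniqueness of the Kerr–Newman black hole solution, *J. Phys. A* 15 (1982).

[Mo] I. Mondello, The local Yamabe constant of Einstein stratified spaces, *Ann. Inst. H. Poincaré Anal. Non Linéaire* 34 (2017).

[Ob] M. Obata, The conjectures on conformal transformations of Riemannian manifolds, *J. Differential Geom.* 6 (1971).

[Oh] H. S. Oh, Toral actions on 5-manifolds, *Trans. Amer. Math. Soc.* 278 (1983).

[OR] P. Orlik, F. Raymond, Actions of the torus on 4-manifolds I, *Trans. Amer. Math. Soc.* 152 (1970).

[Oz] T. Ozuch, Positive Einstein metrics on infinitely many four-manifolds, arXiv:2610.08052.

[SZ] R. Schoen, X. Zhou, Convexity of reduced energy and mass angular momentum inequalities, *Ann. Henri Poincaré* 14 (2013).

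[SWW] U. Semmelmann, C. Wang, M. Y.-K. Wang, Linear instability of Sasaki Einstein and nearly parallel $G_2$ manifolds, *Internat. J. Math.* 33 (2022).
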